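\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathscr D}
\newcommand{\sP}{\mathsf P}
\newcommand{\tphi}{\tilde\phi}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Active particles near criticality]{Nonlinear Fluctuations of Active Brownian Particles at the Critical Point of Motility-Induced Phase Separation}
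\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional active Brownian particles whose speed depends on the locally sensed density. The dynamics is not reversible and its invariant measure is unknown. Near the critical point of motility-induced phase separation, and as the number of sensed neighbours diverges, we prove that the rescaled density converges to the Wick-renormalized stochastic Cahn--Hilliard equation with conservative noise. The limit is the equilibrium Model B dynamics of the $\Phi^4_2$ field. This establishes the weak universality form of the conjecture that this non-equilibrium critical point belongs to the Ising class. We also compute the coefficients of the limit and the logarithmic shift of the critical speed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Self-propelled particles that slow down in crowded regions can separate into a dense and a dilute phase without any attractive force. Tailleur and Cates \cite{TC08} discovered this motility-induced phase separation for particles whose speed is a function of the density around them, a mechanism called quorum sensing; see \cite{CT13,CT15}. We study the Brownian version of their model in two dimensions.

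Let $n\in\mathbb N$, $\eps=n^{-1/4}$ and $\T_\eps=(\R/\eps^{-1}\mathbb Z)^2$. The particles have positions $x_i\in\T_\eps$ and orientations $\theta_i\in\Sp=\R/2\pi\mathbb Z$, which evolve by
\begin{equation}\label{particles}
dx_i=(1+\eps^2b_\eps)\,v\big(K*\rho(x_i)\big)\,e(\theta_i)\,dt+\sqrt{2D}\,dB_i,\qquad
d\theta_i=\sqrt2\,dB_i',\qquad \rho=\eps^2\sum_{j=1}^n\delta_{x_j}.
\end{equation}
Here $e(\theta)=(\cos\theta,\sin\theta)$, $D>0$, and the $B_i$, $B_i'$ are independent Brownian motions. The kernel $K$ describes the sensing, and the number $b_\eps$ tunes the speed. The mean density is one, and each particle senses about $\eps^{-2}$ others.

If the noise is neglected and the orientations are eliminated, one formally obtains
\begin{equation}\label{hydro}
\partial_t\rho=\nabla\cdot\big(\sD(\rho)\nabla\rho\big),\qquad
\sD(\rho)=D+\tfrac12v(\rho)\big(v(\rho)+\rho v'(\rho)\big).
\end{equation}
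A homogeneous state is unstable when $\sD<0$. The unstable range of densities closes at a critical point, where $\sD$ has a double zero.

The system \eqref{particles} violates detailed balance. Its flux contains terms such as $\nabla|\nabla\rho|^2$ and $\Delta\rho\,\nabla\rho$, which do not come from a free energy \cite{WTS14,TNC18}. It is conjectured that the critical point nevertheless lies in the class of the equilibrium liquid-gas transition, that is, the Ising class with Model B dynamics \cite{HH77}. The perturbative renormalization group supports this at weak activity \cite{CNC18}. Simulations of various models have been reported both against it \cite{SDS18} and in favour of it \cite{PL19,MPC21,GM22}.

For the Ising model itself, Giacomin, Lebowitz and Presutti \cite{GLP99} gave the link with Model B a precise form, now called weak universality: as the number of interacting neighbours diverges, the critical fluctuation field should converge to the stochastic Cahn--Hilliard equation. We prove the same statement for \eqref{particles}. The fluctuation field is
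\begin{equation}\label{field}
X_\eps(t,x)=\eps^{-1}\Big((K*\rho)(\eps^{-4}t,\eps^{-1}x)-1\Big),\qquad x\in\T^2=(\R/\mathbb Z)^2,
\end{equation}
and the limit is
\begin{equation}\label{SCH}
\partial_tX=\Delta\big(-\nu\Delta X+g:\!X^3\!:+\,aX\big)+\sqrt{2\mu}\,\nabla\cdot\xi,\qquad X(0)=X_0,
\end{equation}
where $\xi$ is an $\R^2$-valued space-time white noise.

\subsection{Main results}
We make the following assumptions and write $v_j=v^{(j)}(1)$.
\begin{description}
\item[Assumption (A1)] $K$ is a non-negative radial Schwartz function on $\R^2$ with $\int K=1$.
\item[Assumption (A2)] $v$ is smooth, $v$ and all its derivatives are bounded, $v_0>0$, and
\[
\sD(1)=\sD'(1)=0,\qquad \sD''(1)>0.
\]
\item[Assumption (A3)] At time zero the particles are independent, with uniform orientations and with spatial density $\eps^2(1+\eps X_0(\eps x))$. Here $X_0\in C^\infty(\T^2)$ has mean zero.
\end{description}
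For example, (A2) holds if $v(\rho)=\sqrt D\,(4-3\rho)$ near $\rho=1$. Define
\begin{equation}\label{constants}
\mu=D+\frac{v_0^2}2,\qquad
\nu=\frac\mu4\int|x|^2K\,dx+D^2+\frac{Dv_0^2}{16},\qquad
g=\frac{\sD''(1)}6 .
\end{equation}

\begin{theorem}\label{main}
Assume (A1)--(A3). There is a constant $c_*=c_*(K,v,D)$ with the following property. Let $a\in\R$ and
\begin{equation}\label{tuning}
b_\eps=\frac1{2D}\Big(\frac{3g\mu}{2\pi\nu}\log\frac1\eps+c_*-a\Big).
\end{equation}
Then for all $T,\alpha>0$, the field $X_\eps$ converges in law in $C([0,T];\cC^{-\alpha}(\T^2))$, as $n\to\infty$, to the solution of \eqref{SCH} in the sense of Definition \ref{def-sol}.

Tested against finitely many smooth functions, the unsmoothed field $n^{1/4}\big(n^{-1}\sum_i\delta_{\eps x_i(\eps^{-4}t)}-1\big)$ has the same limit in $C([0,T])$.
\end{theorem}

Equation \eqref{SCH} is the conservative Langevin dynamics of the $\Phi^4_2$ measure with zero mean \cite{RYZ21}. Time-reversal symmetry is therefore restored in the limit. The non-variational terms leave no trace except in $c_*$, which the proof gives as a finite sum of convergent integrals.

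\begin{remark}
The theorem concerns weak universality on finite macroscopic time intervals. It does not determine the critical exponents when the number of sensed neighbours is fixed. It also does not cover particles with short-range repulsion.
\end{remark}

\subsection{Key ideas and technical comments}
A related argument appears in the work of Wu \cite{Wu25} on a regularized fluctuating Ising--Kac--Kawasaki equation in one dimension. That argument has two parts. The first uses the mixing entropy instead of the free energy. By Young's inequality, the diverging diffusion then absorbs the diverging interaction exactly up to the critical temperature. The second part expands what survives this cancellation, and writes the equation as a Cahn--Hilliard equation plus remainders. Neither part relies on detailed balance, which suggests looking at systems such as \eqref{particles}. Our proof contains a linear analogue of the first part and shares the aim of the second.

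\textbf{Entropy dissipation at the threshold.}
The nonlinear entropy bound of \cite{Wu25} diverges for white noise. We use instead the quadratic part of the mixing entropy, with a weight on the density. A similar absorption then shows that every non-zero frequency is damped at the critical point (Lemma \ref{lem-entropy}). A single slow field $\phi$ remains, which relaxes at rate $\nu|k|^4$.

\textbf{Expansion of the flux.}
In the units of \eqref{particles}, the flux of $\phi$ has the form $\eps J_2+\eps^2J_3+\eps^3J_4+\cdots$, where $J_m$ has degree $m$ in the fluctuation. We need it up to $o(\eps^3)$. In two dimensions the $J_m$ have order one pointwise, so the remainders cannot be bounded directly as in \cite{Wu25}. We remove them with correctors, using three facts.
\begin{enumerate}
\item Terms that contain a fast variable have correctors with rapidly decaying kernels.
\item By parity, the slow part of $J_2$ is the divergence of a stress. By criticality, this stress vanishes to second order at low frequency.
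\item A flux is a vector, so it averages to zero in an isotropic homogeneous state.
\end{enumerate}
The correctors for the slow terms have long-range kernels. The second fact makes their tails just small enough. The outcome is a closed scalar equation with an error that is a positive power of $\eps$ (Proposition \ref{prop-reduction}).

\textbf{Gaussian coupling.}
With this precision, the particle noise can be replaced by a Gaussian noise. The Da Prato--Debussche argument \cite{DPD03} then gives the convergence and closes the a priori bound. No estimate on iterated integrals of the particle martingales is needed.

\subsection{Nonlinear fluctuations of critical particle systems}
For Glauber dynamics, the conjecture of \cite{GLP99} was proved in \cite{BPRS93,FR95}, \cite{MW17} and \cite{GMW25} in dimensions one, two and three respectively. For conservative dynamics, Wu \cite{Wu25} treats the regularized one-dimensional equation. Zhang \cite{Zha26} treats the one-dimensional Kawasaki dynamics, with the Gibbs measure as reference measure. All of these start from equilibrium spin models, and \eqref{particles} has no such reference measure. We know of no earlier non-Gaussian scaling limit at the critical point of motility-induced phase separation, in any dimension.

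\subsection{Comments on the literature}\

\textbf{Active particles.}
Hydrodynamic limits for active lattice gases were obtained in \cite{Eri21,KEBT18}. Their Gaussian fluctuations were computed in \cite{ARKL21}. The closest prediction to Theorem \ref{main} is the numerical study \cite{GM22} of quorum-sensing particles.

\textbf{Correctors.}
The perturbed test function method goes back to \cite{PSV77}. It was used to eliminate fast modes in stochastic equations with quadratic nonlinearity in \cite{BHP07}, and it is related to the It\^o trick of \cite{GJ13}. Writing a two-body flux as the divergence of a stress is the device of Irving and Kirkwood \cite{IK50}.

\textbf{The limiting equation.}
Global well-posedness of \eqref{SCH} in $H^{-1}$ is due to R\"ockner, Yang and Zhu \cite{RYZ21}; see also \cite{Yam26}. We need a bound in a H\"older norm, so we include a short proof of it.

\subsection{Structure of the paper}
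Section \ref{sec-2} derives the equation for the fluctuation and sets up the calculus of local polynomials. Section \ref{sec-3} contains the entropy and martingale estimates. Section \ref{sec-4} expands the flux. Theorem \ref{main} is proved in Section \ref{sec-5}. Appendix \ref{sec-A} shows that the limit does not explode.

\section{Preliminaries}\label{sec-2}

\subsection{Notations}
Sections \ref{sec-2}--\ref{sec-4} use the space and time units of \eqref{particles}, except for Subsection \ref{subsec-limit}. The circle $\Sp$ carries the normalized Lebesgue measure, and $\bar u=\int u\,d\theta$. The operators $\nabla$ and $\Delta$ act on $x$. We write $(\cdot,\cdot)$ for the duality pairing, $[\cdot]$ for quadratic variation, and $\jb y=(1+|y|^2)^{1/2}$. A Fourier multiplier is denoted by its symbol. We set $B^s_p=B^s_{p,\infty}(\T^2)$ and $\cC^s=B^s_\infty$, and use the standard product and smoothing estimates in these spaces \cite{BCD11}. Implicit constants never depend on $\eps$, and ``w.h.p.'' means with probability tending to one.

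For a distribution $u$ on $\T_\eps\times\Sp$, let $\|u\|$ be its norm in the dual of $W^{10,1}(\T_\eps\times\Sp)$. Then $u$ is a sum of derivatives of order at most ten of functions bounded by $C\|u\|$. Multiplication by a $C^{10}_b$ function is bounded for this norm, and
\begin{equation}\label{bessel}
\|u\|\lesssim\|(1-\Delta-\partial_\theta^2)^{-5}u\|_\infty .
\end{equation}

\subsection{Derivation of the equation}
Define $u$ by $\eps^2\sum_i\delta_{(x_i,\theta_i)}=1+\eps u$, so that $X_\eps(t,x)=K*\bar u(\eps^{-4}t,\eps^{-1}x)$. Write $b=b_\eps$. Until Section \ref{sec-5} we only use $|b|\lesssim|\log\eps|$. Fix $T>0$ and a small $\kappa>0$, and put
\[
c_0=10^{-4},\qquad L=\eps^{3/5},\qquad \tau=T\eps^{-4}\wedge\inf\{t:\|u(t)\|\ge\eps^{-\kappa}\}.
\]
The symbol $O_*(B)$ denotes a quantity that is $\lesssim\eps^{-C\kappa}B$ for $t\le\tau$, where $C$ does not depend on $\kappa$. Functions of $x$ are measured in the supremum norm, and fields on $\T_\eps\times\Sp$ in the norm $\|\cdot\|$. We take $\kappa$ so small that $C\kappa<c_0/2$ for the finitely many constants $C$ that occur.

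Let
\[
\cB_j(u)=-e(\theta)\Big[\frac{v_{j-1}}{(j-1)!}(K*\bar u)^{j-1}u+\frac{v_j}{j!}(K*\bar u)^j\Big],\qquad
A=D\Delta+\partial_\theta^2+\nabla\cdot\cB_1 .
\]
It\^o's formula and the Taylor expansion of $v$ give
\begin{equation}\label{equ}
du=Au\,dt+\nabla\cdot\cB\,dt+dM,\qquad
\cB=\eps\cB_2+\eps^2(\cB_3+b\cB_1)+\eps^3(\cB_4+b\cB_2)+O_*(\eps^4).
\end{equation}
Here $M$ is a continuous martingale, and
\begin{equation}\label{bracket}
\frac d{dt}[M(h)]=2\big(1+\eps u,\ D|\nabla h|^2+|\partial_\theta h|^2\big)\lesssim\|h\|_{H^3}^2\qquad(t\le\tau).
\end{equation}
The inequality holds because $1+\eps u$ is a positive measure whose mass in each unit cube is bounded before $\tau$. We denote by $\cL$ the generator of \eqref{particles}.

\subsection{Local polynomials}
A \emph{monomial} of degree $m$ is a map of the form
\[
J(u)(x)=\int_{(\R^2\times\Sp)^m}\Phi(y_1,\theta_1,\dots,y_m,\theta_m)\prod_{i=1}^mu(x+y_i,\theta_i).
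\]
The kernel $\Phi$ is smooth, symmetric and tensor-valued, and may depend on $\eps$. The field $u$ is extended periodically. We also write $J(u_1,\dots,u_m)$ for the associated multilinear map, and call the Fourier transform of $\Phi$ in $y$ the symbol of $J$. The notation $\|J\|_s\lesssim B$ means that
\[
\int\jb y^s|\partial^\alpha\Phi|\le C_\alpha B\qquad\text{for every multi-index $\alpha$ in $(y,\theta)$}.
\]
If $\|J\|_0\lesssim B$, then $J(u)=O_*(B)$.

\begin{definition}
A \emph{local polynomial} is a finite sum of monomials such that
\begin{enumerate}
\item each monomial is covariant under the simultaneous action of $O(2)$ on $x$ and $e(\theta)$;
\item $\int\jb{Ly}^N|\partial^\alpha\Phi|\le C_{\alpha,N}\,\eps^{-C}$ for all $\alpha$ and $N$, with $C$ independent of $\alpha$ and $N$.
\end{enumerate}
It is \emph{regular} if its kernels are Schwartz functions that do not depend on $\eps$. It is a \emph{flux} if it is vector-valued, and a \emph{stress} if it is matrix-valued. \emph{Scalar} monomials are defined in the same way, but act on functions of $x$ alone.
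\end{definition}

Evaluate at the constant field $u=1$. By covariance, $J(1)=0$ for every homogeneous flux, and $H(1)$ is a multiple of the identity for every stress.

Let $G$ be a local polynomial with $\|G\|_0\lesssim B$, and let $\mathrm dG[h]$ be its derivative in the direction $h$. By \eqref{equ} and \eqref{bracket},
\begin{equation}\label{generator}
\cL G=\cL_0G+\Gamma_0G+\eps(\cL_1G+\Gamma_1G)+\eps^2\cL_2G+O_*(\eps^3B+\eps^{10}),
\end{equation}
where
\[
\cL_0G=\mathrm dG[Au],\qquad \cL_1G=\mathrm dG[\nabla\cdot\cB_2],\qquad \cL_2G=\mathrm dG[\nabla\cdot(\cB_3+b\cB_1)].
\]
The terms $\Gamma_0G$ and $\Gamma_1G$ are the It\^o corrections. For a monomial, apply $m(m-1)(D\nabla_{y_1}\cdot\nabla_{y_2}+\partial_{\theta_1}\partial_{\theta_2})$ to $\Phi$ and restrict to $(y_1,\theta_1)=(y_2,\theta_2)$. Integrating this variable against $1$ gives $\Gamma_0G$, of degree $m-2$. Integrating it against $u$ gives $\Gamma_1G$, of degree $m-1$.

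On the torus there are further It\^o terms, with $y_1-y_2\in\eps^{-1}\mathbb Z^2\setminus\{0\}$. By property (2), they are smaller than every power of $\eps$, and we omit such terms from now on. By the Sobolev trace inequality, all operations in \eqref{generator} preserve local polynomials and bounds on $\|\cdot\|_s$, up to the factor $b$.

\subsection{Well-posedness of the limit}\label{subsec-limit}
Let $W$ be a cylindrical Wiener process on $L^2(\T^2)$. The noise $\nabla\cdot\xi$ has the law of $\sqrt{-\Delta}\,\partial_tW$. Put
\[
Z(t)=\int_0^te^{-\nu(t-s)\Delta^2}\sqrt{-2\mu\Delta}\,dW(s).
\]
Let $Z_R$ be the projection of $Z$ on the frequencies $k\in2\pi\mathbb Z^2$ with $|k|\le R$, and let $\sigma^R=\frac\mu\nu\sum_{0<|k|\le R}|k|^{-2}$. As $R\to\infty$, the fields $Z_R^2-\sigma^R$ and $Z_R^3-3\sigma^RZ_R$ converge in $L^q(\Omega\times[0,T];\cC^{-\iota})$, for all $q<\infty$ and $\iota>0$. The limits $Z^{:2:}$ and $Z^{:3:}$ are continuous in $\cC^{-\iota}$ for $t>0$; see \cite{DPD03,RYZ21}.

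\begin{definition}\label{def-sol}
The solution of \eqref{SCH} is $X=Z+w$, where $w\in C([0,T];\cC^{1/2})$ is a mild solution of
\begin{equation}\label{shifted}
\partial_tw=-\nu\Delta^2w+\Delta\big[g(w^3+3Zw^2+3Z^{:2:}w+Z^{:3:})+a(Z+w)\big],\qquad w(0)=X_0 .
\end{equation}
\end{definition}

\begin{proposition}\label{prop-global}
Almost surely, \eqref{shifted} has a unique such solution on $[0,T]$.
\end{proposition}

The proof is given in Appendix \ref{sec-A}.

\section{Uniform estimates}\label{sec-3}

\subsection{Entropy dissipation for the linearized equation}
Put $\beta(k)=-v_1\hat K(k)/v_0$. At frequency $k\in\R^2$, the operator $A$ acts on functions of $\theta$ by
\[
A(k)u=\partial_\theta^2u-D|k|^2u-iv_0\,k\cdot e\,\big(u-\beta(k)\bar u\big).
\]
The condition $\sD(1)=0$ reads $\frac12v_0^2(\beta(0)-1)=D$. By (A1), $\beta(k)<\beta(0)$ for $k\ne0$.

\begin{lemma}\label{lem-entropy}
For $k\ne0$, the spectrum of $A(k)$ lies in $\{\operatorname{Re}z<0\}$. There is $k_0>0$ such that, for $|k|\le k_0$, the operator $A(k)$ has a simple eigenvalue
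\[
\Lambda(k)=-\nu|k|^4+O(|k|^6),
\]
and the rest of its spectrum lies in $\{\operatorname{Re}z\le-1/2\}$. The function $\Lambda$ is smooth, real and radial. The right and left eigenvectors, normalized by $\int r\,d\theta=\int\ell r\,d\theta=1$, are smooth and covariant, and
\begin{equation}\label{eigen}
r=1-i(v_0+v_1)k\cdot e+O(|k|^2),\qquad \ell=1-iv_0k\cdot e+O(|k|^2).
\end{equation}
\end{lemma}

\begin{proof}
The resolvent is compact, so the spectrum consists of eigenvalues. Let $\partial_tu=A(k)u$ and $u^\perp=u-\bar u$. The quadratic part of the mixing entropy is proportional to $|\bar u|^2+\|u^\perp\|_2^2$. We use the weighted version
\[
\Psi=|\beta-1|\,|\bar u|^2+\|u^\perp\|_2^2 .
\]
The transport of $u^\perp$ is skew-symmetric. The cross terms cancel if $\beta\le1$ and add up if $\beta>1$. Hence
\[
\tfrac12\partial_t\Psi\le-D|k|^2\Psi-\|u^\perp\|_2^2+\sqrt2\,(\beta-1)_+v_0|k|\,|\bar u|\,\|u^\perp\|_2 .
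\]
By Young's inequality, the last term is at most
\[
\|u^\perp\|_2^2+\tfrac12v_0^2(\beta-1)_+^2|k|^2|\bar u|^2
=\|u^\perp\|_2^2+\frac{(\beta-1)_+}{\beta(0)-1}\,D|k|^2\,|\beta-1|\,|\bar u|^2 .
\]
The fraction is less than one for $k\ne0$, so $\Psi$ decays exponentially. This proves the first claim when $\beta(k)\ne1$. When $\beta(k)=1$, it shows that $u^\perp$ decays, and then so does $\bar u$.

The eigenvalue $0$ of $A(0)=\partial_\theta^2$ is simple. Perturbation theory gives $\Lambda$, $r$, $\ell$ and \eqref{eigen}. Covariance makes $\Lambda$ radial, and then $A(-k)=\overline{A(k)}$ makes it real.

To compute $\nu$, take $k=(|k|,0)$ and $q=v_0|k|/2$. The angular Fourier coefficients $r_j=r_{-j}=O(|k|^{|j|})$ of $r$ satisfy
\begin{gather*}
\Lambda=-D|k|^2-2iqr_1,\qquad(\Lambda+1+D|k|^2)r_1=-iq(1-\beta+r_2),\\
(\Lambda+4+D|k|^2)r_2=-iq(r_1+r_3).
\end{gather*}
Therefore
\[
\Lambda=-D|k|^2+\frac{2q^2(\beta-1)}{1+\Lambda+D|k|^2+q^2/4}+O(|k|^6).
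\]
Since $2q^2(\beta-1)=D|k|^2-\frac\mu4|k|^4\int|x|^2K+O(|k|^6)$, we obtain \eqref{constants}.
\end{proof}

Fix smooth radial cutoffs $\chi$ and $\tilde\chi$, supported in $\{|k|<k_0\}$, with $\chi=1$ near $0$ and $\tilde\chi=1$ on the support of $\chi$. The \emph{slow field} $\phi$ and the associated operators are
\[
\hat\phi(k)=\chi(k)\int\ell(k,\theta)\hat u(k,\theta)\,d\theta,\qquad \sP u=r\phi,\qquad S_t=e^{tA},\qquad \tilde S_t=S_t(1-\sP).
\]
We abbreviate the first formula to $\phi=\chi\ell u$. Let $p_t$ be the convolution kernel of $\tilde\chi e^{t\Lambda}$. Then $S_t\sP u=\sP S_tu=r\,p_t*\phi$.

\begin{lemma}\label{lem-semigroup}
For all $m$ and $s\ge0$, the transpose of $\tilde S_t$ has norm $\lesssim e^{-ct}$ on $W^{m,1}(\R^2\times\Sp;\jb x^s)$. From this space to the one of order $m+1$, it has norm $\lesssim t^{-1/2}e^{-ct}$. With $\lambda_t=(1+t)^{-1/4}$,
\begin{equation}\label{heat}
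|\partial^\alpha p_t(x)|\lesssim\lambda_t^{2+|\alpha|}\jb{\lambda_tx}^{-N}\qquad\text{for all }\alpha,N.
\end{equation}
For a monomial $J$ of degree $m$, we have $\|J\circ S_t\|_s\lesssim\lambda_t^{-s}\|J\|_s$. If $J(1)=0$, then also
\begin{equation}\label{decay}
\|J(S_tu)\|_\infty\lesssim\lambda_t^{1/2}\,\|J\|_{1/2}\,\|u\|^m .
\end{equation}
\end{lemma}

\begin{proof}
For $t\le1$, the bounds on $\tilde S_t$ follow from Duhamel's formula around the heat semigroup of $D\Delta+\partial_\theta^2$. Indeed, $\nabla\cdot\cB_1$ has order one and is built from smooth coefficients and a Schwartz convolution.

Let $t\ge1$. On each $H^m(\Sp)$, the operator $A(k)$ differs from $\partial_\theta^2-D|k|^2$ by an operator of norm $O(|k|)$. For large $k$ this gives the decay $e^{-ct|k|^2}$. For $k$ in a compact set, Lemma \ref{lem-entropy} and analyticity of the semigroup give the decay $e^{-ct}$ for the symbol of $\tilde S_t$. The semigroup is smoothing in $\theta$, and by Duhamel's formula a derivative in $k$ costs a power of $t\jb k$. So the kernel of $\tilde S_t$ decays exponentially in the Schwartz topology.

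The symbol of $p_t$, written as a function of $k/\lambda_t$, stays bounded in the Schwartz space. This gives \eqref{heat}, and the bound on $J\circ S_t$ follows.

For \eqref{decay}, let $\varphi=p_t*\phi$. Since $r(0)=1$, we have $\|S_tu-\varphi\|+\|\nabla\varphi\|_\infty\lesssim\lambda_t\|u\|$. Moreover $J(1)=0$ gives
\[
J(\varphi)(x)=\int\Phi\,\Big(\prod_i\varphi(x+y_i)-\varphi(x)^m\Big),
\]
and the bracket is $\lesssim(\lambda_t|y|)^{1/2}\|u\|^m$.
\end{proof}

\subsection{Martingale estimates}
We use the following principle. Consider random variables indexed by a box whose sides are polynomial in $\eps^{-1}$. Suppose that their $L^q$ norms are $\lesssim B$ for every $q$, and that their increments have $L^q$ norm $\lesssim B\cdot(\text{distance})^{1/2}$. Kolmogorov's criterion on unit cubes and a union bound show that w.h.p.\ their supremum is at most $\eps^{-\iota}B$, for each $\iota>0$.

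In particular, let $\mathcal M$ be a continuous martingale with values in functions on $\T_\eps$. The Burkholder--Davis--Gundy inequality and $\|\nabla p_t\|^2_{L^2(\T_\eps)}\lesssim(1+t)^{-1}$ give
\begin{equation}\label{mart}
\frac d{dt}[\mathcal M(\psi)]\le B^2\|\nabla\psi\|_{L^2}^2\ \text{ for all }\psi
\quad\Longrightarrow\quad
\sup_{t\le\tau}\Big\|\int_0^tp_{t-s}*d\mathcal M\Big\|_\infty\le\eps^{-\iota}B\quad\text{w.h.p.}
\end{equation}
Define $\mu(k)$ by $\mu(k)|k|^2=\int\big(D|k|^2|\ell|^2+|\partial_\theta\ell|^2\big)d\theta$. By \eqref{eigen}, this is a smooth positive radial function with $\mu(0)=\mu$.

\begin{proposition}\label{prop-noise}
W.h.p.\ $\|u(0)\|\le\eps^{-\kappa/4}$ and $\sup_{t\le\tau}\|(1-\sP)u(t)\|\lesssim\eps^{-\kappa/4}$. On an extension of the probability space there is a cylindrical Wiener process $W^\eps$ on $L^2(\T_\eps)$ such that w.h.p.
\[
\int_0^tp_{t-s}*\chi\ell\,dM=\zeta(t)+O_*(\eps),\qquad
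\zeta(t):=\int_0^tp_{t-s}*\chi\sqrt{2\mu(k)}\,|k|\,dW^\eps .
\]
Moreover, $\sup_{t\le\tau}\|\zeta(t)\|_\infty\le\eps^{-\kappa/4}$ w.h.p.
\end{proposition}

\begin{proof}
The mean of $u(0)$ is $X_0(\eps x)$. By Rosenthal's inequality,
\begin{equation}\label{rosenthal}
\big\|\big(u(0)-X_0(\eps\cdot),h\big)\big\|_{L^q(\Omega)}\lesssim\|h\|_{L^2}+\eps\|h\|_\infty .
\end{equation}
Let $h_z$ be the Green function of $(1-\Delta-\partial_\theta^2)^5$ centred at $z$. It is bounded in $W^{9,1}$. So \eqref{bessel}, \eqref{rosenthal} and the principle above give the bound on $u(0)$.

Next,
\[
(1-\sP)u(t)=\tilde S_tu(0)+\int_0^t\tilde S_{t-s}\nabla\cdot\cB\,ds+\int_0^t\tilde S_{t-s}\,dM .
\]
By Lemma \ref{lem-semigroup}, the first term is $\lesssim\eps^{-\kappa/4}$ and the second is $O_*(\eps)$. Test the third against $h_z$. By \eqref{bracket} and the embedding $W^{5,1}\subset H^3$, its quadratic variation is bounded. Increments in $(t,z)$ cost at most two more derivatives, so the principle applies.

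For the coupling, let $\mathcal H$ be the finite-dimensional space of real mean-zero functions with spectrum in the support of $\chi$. By \eqref{bracket}, the covariance rate of $\ell M$ on $\mathcal H$ is $C^0+\eps C^1_t$, where $C^0=2\mu(k)|k|^2$. Since $\partial_\theta\ell=O(|k|)$,
\[
|C^1_t(\psi,\psi)|\lesssim\|u\|\,\|\nabla\psi\|_{L^2}^2\lesssim\eps^{-\kappa}C^0(\psi,\psi).
\]
So $\tilde M=(C^0)^{-1/2}\ell M$ has covariance rate $1+E_t$, where $E_t$ has operator norm $O_*(\eps)$. Define $dW^\eps=(1+E_t)^{-1/2}d\tilde M$ on $\mathcal H$ up to time $\tau$. Complete it with independent Brownian motions for later times and for the other modes. By L\'evy's theorem, $W^\eps$ is a cylindrical Wiener process. The covariance rate of $\tilde M-W^\eps$ on $\mathcal H$ is $O_*(\eps^2)$. Both remaining claims now follow from \eqref{mart}.
\end{proof}

\section{Expansion of the flux}\label{sec-4}

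Let $J_j=\chi\ell\cB_j$. These are regular fluxes, and \eqref{equ} gives
\begin{equation}\label{flux}
d\phi=\Lambda\phi\,dt+\nabla\cdot\cJ\,dt+\chi\ell\,dM,\qquad
\cJ=\eps J_2+\eps^2(J_3+bJ_1)+\eps^3(J_4+bJ_2)+O_*(\eps^4).
\end{equation}
We call a random vector field $F$ \emph{negligible} if w.h.p.
\[
\int_0^tp_{t-s}*\nabla\cdot F(s)\,ds=O_*(\eps^{c_0}),
\]
and we write $F\equiv F'$ if $F-F'$ is negligible. The goal of this section is the following result.

\begin{proposition}\label{prop-reduction}
There are constants $c_\eps$, depending only on $\eps,K,v,D$ and the cutoffs, which converge as $\eps\to0$ and satisfy
\[
\cJ\equiv\eps^2\nabla\chi\big[g\phi^3+(c_\eps-2Db)\phi\big].
\]
\end{proposition}

\subsection{Negligible fluxes}

\begin{lemma}\label{lem-negligible}
The following fields are negligible:
\begin{enumerate}
\item[(a)] fields that are constant in space;
\item[(b)] fields $\nabla^jF$ with $j\in\{0,1,2\}$ and $F=O_*(\eps^{3-j+c_0})$, for any contraction of indices;
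\item[(c)] fields $\cL G$, where $G$ is a flux with $\|G\|_0\lesssim\eps^{c_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. Part (b) follows from $\int_0^{T\eps^{-4}}\|\nabla^{j+1}p_t\|_{L^1}\,dt\lesssim\eps^{j-3}$.

For (c), write $dG(u)=\cL G\,dt+dM^G$ and integrate by parts in time. The boundary terms and the term containing $\partial_tp$ are $O_*(\eps^{c_0})$, because $\int_0^\infty\|\nabla\partial_tp_t\|_{L^1}\,dt<\infty$.

The martingale $(\nabla\psi,M^G)$ has the quadratic variation \eqref{bracket}, with $h$ the functional derivative of $(\nabla\psi,G(u))$. For a monomial of degree $m$,
\[
|\partial^\alpha h(z,\theta)|\le\|u\|^{m-1}\big(|\nabla\psi|*k_\alpha(\cdot,\theta)\big)(z),\qquad
\sup_\theta\|k_\alpha(\cdot,\theta)\|_{L^1}\lesssim\eps^{c_0}.
\]
Hence $\|h\|_{H^3}=O_*(\eps^{c_0})\|\nabla\psi\|_{L^2}$, and \eqref{mart} applies.
\end{proof}

The next lemma handles terms that are exactly on the borderline of (b). Its proof uses the identity
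\begin{equation}\label{homological}
J=J\circ S_{t_*}-\cL_0G,\qquad G=\int_0^{t_*}J\circ S_t\,dt .
\end{equation}

\begin{lemma}\label{lem-average}
\begin{enumerate}
\item[(i)] Let $J$ be a flux of degree at most four with $\|J\|_{1/2}\lesssim\eps^{-c_0}$. Then $\eps^3J\equiv0$.
\item[(ii)] Let $H$ be a linear stress with $\|H\|_{1/2}\lesssim\eps^{-33c_0}$, and write $H(1)=h\,\mathrm{Id}$. Then $\eps^2\nabla\cdot H\equiv\eps^2h\nabla\phi$.
\item[(iii)] Let $H$ be a linear scalar flux with kernel $\Phi$ and $\|H\|_2\lesssim|\log\eps|$. Write $\int\Phi\otimes y\,dy=h\,\mathrm{Id}$. Then $\eps^2H(\phi)\equiv\eps^2h\nabla\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be a monomial with $J(1)=0$ and $\|J\|_{1/2}\lesssim\eps^{-c}$, where $c\in\{c_0,33c_0\}$. Use \eqref{homological} with $t_*=\eps^{-16c}$. By Lemma \ref{lem-semigroup}, $\|G\|_{1/2}\lesssim\eps^{-33c}$ and $J(S_{t_*}u)=O_*(\eps^c)$. Since $1-33c>c$, formula \eqref{generator} gives
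\begin{equation}\label{average}
J=\Gamma_0G-\cL G+O_*(\eps^c).
\end{equation}

For (i), multiply \eqref{average} by $\eps^3$ and take $c=c_0$. By Lemma \ref{lem-negligible}, $\eps^3J\equiv\eps^3\Gamma_0G$. The flux $\Gamma_0G$ has degree at most two. Apply \eqref{average} to it with $c=33c_0$. What remains is a constant.

For (ii), apply \eqref{average} to $J=H-h\phi\,\mathrm{Id}$. Here $\Gamma_0G=0$, since $G$ is linear. Now take $\eps^2\nabla\cdot$ of both sides and use Lemma \ref{lem-negligible}.

For (iii), we have $\int\Phi=0$. Taylor's formula gives $H(\phi)=h\nabla\phi+\nabla^2O_*(1)$, and Lemma \ref{lem-negligible}(b) applies.
\end{proof}

\subsection{Elimination of the fast variables}
For a regular monomial $J$, set
\[
G[J]=\int_0^\infty(J-J\circ\sP)\circ S_t\,dt .
\]
Each term of the integrand has at least one factor $\tilde S_t$. So $G[J]$ is regular by Lemma \ref{lem-semigroup}, and
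\begin{equation}\label{fast}
J=J\circ\sP-\cL_0G[J].
\end{equation}
The term $J\circ\sP=J(r\phi)$ is a regular scalar monomial in $\phi$. We take its symbol to have compact support, by inserting $\tilde\chi$ in each argument. If $J$ is a flux, this symbol is odd.

Let $J$ be a regular flux of degree at most three. Combining \eqref{fast} and \eqref{generator} with Lemmas \ref{lem-negligible} and \ref{lem-average}(i), we get
\begin{equation}\label{fast2}
\eps^2J\equiv\eps^2J\circ\sP+\eps^2\Gamma_0G[J].
\end{equation}
If $J$ is linear, Lemma \ref{lem-average}(iii) then gives $\eps^2J\equiv\eps^2h\nabla\phi$ for a constant $h$. Both statements remain true after multiplication by $b$. For $J_1$, the expansions \eqref{eigen} give
\begin{equation}\label{linear}
h=v_0(v_0+v_1)=-2D .
\end{equation}

Define
\[
G_2=G[J_2],\qquad N_2(\phi)=J_2\circ\sP,\qquad N_3(\phi)=(J_3+\cL_1G_2)\circ\sP .
\]

\begin{lemma}\label{lem-coefficients}
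The symbol of $N_2$ is $O(|k|^3)$, and that of $N_3$ is $ig(k_1+k_2+k_3)+O(|k|^3)$. There is a regular scalar stress $Q$, with symbol $O(|k|^2)$, such that $N_2(\varphi)=\nabla\cdot Q(\varphi)$ whenever $\varphi$ has spectrum in the support of $\chi$.
\end{lemma}

\begin{proof}
The symbols are odd, symmetric and covariant. So the symbol of $N_j$ is $ig_j\sum_lk_l+O(|k|^3)$ for some constant $g_j$.

To find $g_j$, take $b=0$, treat $\eps$ as a formal parameter and work modulo $\eps^3$. Let $\mathcal A(u)=Au+\nabla\cdot\cB$ and $G_3=G[J_3+\cL_1G_2]$. By \eqref{fast},
\begin{equation}\label{formal}
\mathrm d\big(\phi+\eps\nabla\cdot G_2+\eps^2\nabla\cdot G_3\big)[\mathcal A(u)]
=\Lambda\phi+\nabla\cdot\big(\eps N_2(\phi)+\eps^2N_3(\phi)\big).
\end{equation}
Let $\varphi$ be a trigonometric polynomial and $\varrho=1+\eps\varphi$. Insert the slowly varying field
\[
1+\eps u=\big[\varrho-\delta\,e\cdot\nabla(v(\varrho)\varrho)\big](\delta x).
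\]
The terms of order $\delta$ in $\mathcal A(u)$ cancel. Thus $\mathcal A(u)=O(\delta^2)$, and its angular average is $\delta^2\nabla\cdot(\sD(\varrho)\nabla\varphi)+O(\delta^3)$. The correctors carry a divergence, so they contribute $O(\delta^3)$ to the left side of \eqref{formal}. Also $\phi=\varphi(\delta x)+O(\delta)$. Comparing the coefficients of $\delta^2$, we find
\[
\nabla\cdot\big(\sD(1+\eps\varphi)\nabla\varphi\big)=\eps g_2\Delta\varphi^2+\eps^2g_3\Delta\varphi^3\pmod{\eps^3}.
\]
By (A2), $g_2=0$ and $g_3=g$.

Finally, write the symbol of $N_2$ as $\hat N_2(k,p)$, where $k=k_1+k_2$ and $p=(k_1-k_2)/2$. It is even in $p$ and odd in $(k,p)$, so $\hat N_2(0,p)=0$. We can therefore take
\[
\hat Q(k,p)=-i\,\tilde\chi(k_1)\tilde\chi(k_2)\int_0^1(\nabla_k\hat N_2)(sk,p)\,ds .\qedhere
\]
\end{proof}

Introduce the corrected slow field
\[
\tphi=\phi+\eps\nabla\cdot G_2(u).
\]
Its spectrum also lies in the support of $\chi$.

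\begin{lemma}\label{lem-first}
There are a constant $h_1$ and a regular scalar cubic flux $N$, with symbol $O(|k|^3)$, such that
\[
\cJ\equiv\eps\nabla\cdot Q(\tphi)+\eps^2N(\tphi)+\eps^2\nabla\big[g\chi(\phi^3)+(h_1-2Db)\phi\big].
\]
\end{lemma}

\begin{proof}
We discard all fluxes of order $\eps^3$ by Lemma \ref{lem-average}(i). Since $\eps\cL G_2\equiv0$ and $\Gamma_0G_2$ is constant,
\[
\eps J_2\equiv\eps N_2(\phi)+\eps^2(\cL_1G_2+\Gamma_1G_2),\qquad
\eps N_2(\phi)\equiv\eps N_2(\tphi)-2\eps^2N_2(\phi,\nabla\cdot G_2).
\]
So, apart from $\eps N_2(\tphi)$, the flux $\cJ$ consists of $\eps^2$ times the linear flux $bJ_1+\Gamma_1G_2$ and $\eps^2$ times the cubic flux
\[
J=J_3+\cL_1G_2-2N_2(\phi,\nabla\cdot G_2).
\]
Apply \eqref{fast2} to $J$. By Lemma \ref{lem-coefficients}, $J\circ\sP=g\nabla\chi(\phi^3)+N(\phi)$ with $N$ as stated. The linear fluxes $bJ_1$, $\Gamma_1G_2$ and $\Gamma_0G[J]$ give $(h_1-2Db)\nabla\phi$, by \eqref{linear}. Finally, $\eps^2N(\phi)\equiv\eps^2N(\tphi)$.
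\end{proof}

\subsection{Elimination of the non-variational terms}
We first record the drift and the covariation of $\tphi$. By \eqref{flux}, \eqref{fast} and Lemma \ref{lem-coefficients},
\begin{equation}\label{drift}
\cL\tphi=\Lambda\tphi+\eps\nabla^2\!:\!\tilde Q(u)+\eps^2\nabla\cdot O_*(1),\qquad
\tilde Q=Q(\phi)-(\Lambda\Delta^{-1}\nabla\cdot G_2)\,\mathrm{Id}.
\end{equation}
The stress $\tilde Q$ is regular and quadratic, and $\tilde Q(1)=0$. The term of order $\eps$ in \eqref{drift} carries two derivatives, whereas in $\cL\phi$ it carries only one. This is the reason for using $\tphi$.

Consider the functional derivative of $\tphi(x)$ at the point $(z,\theta)$. Its derivatives in $z$ and in $\theta$ are both divergences in $x$ of rapidly decaying kernels. For the part $\chi\ell$ this holds because $\partial_\theta\ell(0,\theta)=0$, and for the part $\nabla\cdot G_2$ it is explicit. Therefore \eqref{bracket} gives
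\begin{equation}\label{covariation}
\frac d{dt}[\tphi(x),\tphi(x')]=\nabla_x\nabla_{x'}\!:\!\sum_{j=0}^3\eps^j\mathbf a_j(x,x';u).
\end{equation}
Here $\mathbf a_j$ has degree $j$ in $u$. Its kernel does not depend on $\eps$, and is a Schwartz function of $x'-x$ and of the positions of the arguments relative to $x$.

Define the scalar correctors
\[
U(\varphi)=\int_0^{L^{-4}}Q(p_t*\varphi)\,dt,\qquad V(\varphi)=\int_0^{L^{-4}}N(p_t*\varphi)\,dt .
\]
As in \eqref{heat}, the kernel of $Q(p_t*\cdot)$ has derivatives bounded by $\lambda_t^{6+|\alpha|}\jb{\lambda_ty}^{-N'}$, for every $N'$. For $N(p_t*\cdot)$ the bound is $\lambda_t^{9+|\alpha|}\jb{\lambda_ty}^{-N'}$. Integrating in $t$, we get
\begin{equation}\label{kernels}
\begin{aligned}
|\partial^\alpha\Phi_U(y)|&\lesssim\jb y^{-2-|\alpha|}\jb{Ly}^{-N'},&& y\in\R^4,\\
|\partial^\alpha\Phi_V(y)|&\lesssim\jb y^{-5-|\alpha|}\jb{Ly}^{-N'},&& y\in\R^6 .
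\end{aligned}
\end{equation}
These kernels and their derivatives converge pointwise as $\eps\to0$. Moreover,
\begin{equation}\label{leftover}
\mathrm dU[\Lambda\tphi]=-Q(\tphi)+O_*(L^2),\qquad \mathrm dV[\Lambda\tphi]=-N(\tphi)+O_*(L^3).
\end{equation}

\begin{lemma}\label{lem-cubic}
We have $\eps^2N(\tphi)\equiv\eps^2h_{2,\eps}\nabla\phi$, where the constants $h_{2,\eps}$ converge.
\end{lemma}

\begin{proof}
By \eqref{kernels}, $\|V\|_0\lesssim L^{-1}$, so $\eps^2\cL V(\tphi)\equiv0$. Expand this term by \eqref{drift} and \eqref{covariation}, and use \eqref{leftover}. Since $\eps^2L^3=\eps^{19/5}$,
\[
\eps^2N(\tphi)\equiv3\eps^3V(\tphi,\tphi,\nabla^2\!:\!\tilde Q)+3\eps^4V(\tphi,\tphi,\nabla\cdot O_*(1))+\sum_{j=0}^3\eps^{2+j}H_j,
\]
where
\[
H_j(x)=3\int\nabla_{y_1}\nabla_{y_2}\Phi_V(y):\mathbf a_j(x+y_1,x+y_2;u)\,\tphi(x+y_3)\,dy .
\]

In the first term, move both derivatives onto $\Phi_V$. The resulting kernel is $O(\jb y^{-7})$ on $\R^6$, so it has a bounded moment of order $1/2$. Replacing $\tphi$ by $\phi$ costs $O_*(\eps^4)$. What remains is $\eps^3$ times a quartic flux, which is negligible by Lemma \ref{lem-average}(i). The second term is $O_*(\eps^4)$, because $\|\nabla\Phi_V\|_{L^1}\lesssim|\log\eps|$.

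In $H_j$, the factor $\mathbf a_j$ confines $y_1-y_2$ to a bounded distance. This leaves a kernel $O(\jb y^{-7})$ on $\R^4$, whose second moment is bounded. So the terms with $j\ge2$ are $O_*(\eps^4)$, and $\eps^3H_1\equiv0$ by Lemma \ref{lem-average}(i). The term $H_0$ is a linear scalar flux evaluated at $\tphi$. Lemma \ref{lem-average}(i) lets us replace $\tphi$ by $\phi$, and then Lemma \ref{lem-average}(iii) applies. The first moment $h_{2,\eps}$ of the kernel converges by dominated convergence.
\end{proof}

\begin{lemma}\label{lem-quadratic}
We have $\eps\nabla\cdot Q(\tphi)\equiv\eps^2h_{3,\eps}\nabla\phi$, where the constants $h_{3,\eps}$ converge.
\end{lemma}

\begin{proof}
\textbf{Step 1. The quadratic corrector.}
By \eqref{kernels}, $\|\nabla\Phi_U\|_{L^1}\lesssim L^{-1}$ and $\|\nabla^2\Phi_U\|_{L^1}\lesssim|\log\eps|$. The flux $\eps\nabla\cdot U(\tphi)$ therefore has norm $\lesssim\eps^{2/5}$, so $\eps\nabla\cdot\cL U(\tphi)\equiv0$. By \eqref{drift}, \eqref{covariation} and \eqref{leftover},
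\[
\eps Q(\tphi)=-\eps\cL U(\tphi)+\eps^2Q_3+\eps H_0+\eps^2H_1+O_*\big(\eps L^2+\eps^3L^{-1}\big),
\]
where now
\[
Q_3(u)=2U\big(\phi,\nabla^2\!:\!\tilde Q(u)\big),\qquad
H_j(x)=\int\nabla_{y_1}\nabla_{y_2}\Phi_U(y):\mathbf a_j(x+y_1,x+y_2;u)\,dy .
\]
The error is $O_*(\eps^{11/5})$, so its divergence is negligible by Lemma \ref{lem-negligible}(b). The term $H_0$ is constant.

The linear stress $H_1$ comes from a kernel $O(\jb y^{-4})$ near the diagonal of $\R^2\times\R^2$. Hence $\|H_1\|_{1/2}\lesssim1$, and $H_1(1)$ converges by dominated convergence. Lemma \ref{lem-average}(ii) applies to it.

\textbf{Step 2. The cubic stress.}
The kernel of $Q_3$ has no bounded moment, so we argue separately. We have $\|Q_3\|_0\lesssim|\log\eps|$. Take $t_*=\eps^{-16c_0}$. Applying \eqref{decay} to $\tilde Q$ gives $Q_3(S_{t_*}u)=O_*(\eps^{2c_0})$. So \eqref{homological}, \eqref{generator} and Lemma \ref{lem-negligible} yield
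\[
\eps^2\nabla\cdot Q_3\equiv\eps^2\nabla\cdot H,\qquad H=\int_0^{t_*}\Gamma_0(Q_3\circ S_t)\,dt .
\]

If $\Gamma_0$ contracts the two arguments of $\tilde Q$, the result is constant in space and is killed by $\nabla^2$. Otherwise it contracts $\phi$ with one argument of $\tilde Q$. This gives a term of the form
\[
\int\nabla^2_{y_2}\Phi_U(y_1,y_2):k_t(y_1-y_2,z,\theta)\,u(x+y_2+z,\theta)\,dy\,dz\,d\theta .
\]
By Lemma \ref{lem-semigroup}, $\int\jb z^{1/2}|\partial^\alpha k_t|\lesssim\lambda_t^{-1/2}$. Also $\sup_{y_1}|\nabla^2\Phi_U(y_1,y_2)|\lesssim\jb{y_2}^{-4}$. It follows that $\|H\|_{1/2}\lesssim t_*^2=\eps^{-32c_0}$, and Lemma \ref{lem-average}(ii) applies to $H$.

\textbf{Step 3. Convergence of $H(1)$.}
Since $S_t1=1$, in Fourier variables
\[
H(1)=\int_0^{t_*}\!\!\int_{\R^2}\hat U(p,-p)\,(p\otimes p):\omega_t(p)\,dp\,dt .
\]
Here $\omega_t(p)$ is a constant multiple of the contraction, at frequency $p$, of the linear maps $\chi\ell S_t$ and $\tilde Q(1,S_t\,\cdot)$. It does not depend on $\eps$ and is supported where $\chi\ne0$.

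Split $S_t=S_t\sP+\tilde S_t$ in the second map. The slow part has symbol $O(|p|)e^{t\Lambda(p)}\ell(p)$, because $\tilde Q(1)=0$. The two derivatives in the contraction each give another factor $O(|p|)$. Therefore
\[
|\omega_t(p)|\lesssim|p|^3e^{-ct|p|^4}+e^{-ct},\qquad\int_0^\infty|\omega_t(p)|\,dt\lesssim|p|^{-1}.
\]
Moreover, $|\hat U(p,-p)|\lesssim|p|^{-2}$, and $\hat U(p,-p)$ converges for $p\ne0$. Since $|p|^{-1}$ is locally integrable in two dimensions, $H(1)$ converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reduction}]
Combine Lemmas \ref{lem-first}, \ref{lem-cubic} and \ref{lem-quadratic}, and set $c_\eps=h_1+h_{2,\eps}+h_{3,\eps}$. We may replace $\phi$ by $\chi\phi$ in the linear term. Indeed, $1-\chi$ vanishes near the origin, so $\nabla(1-\chi)\phi=\nabla^2O_*(1)$.
\end{proof}

\section{Convergence of $\{X_\eps\}$}\label{sec-5}

We now pass to macroscopic variables. Let
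\[
\phi_\eps(t,x)=\phi(\eps^{-4}t,\eps^{-1}x),\qquad Z_\eps(t,x)=\zeta(\eps^{-4}t,\eps^{-1}x),\qquad \tau_\eps=\eps^4\tau .
\]
For $k\in2\pi\mathbb Z^2$, put $\Lambda_\eps(k)=\eps^{-4}\Lambda(\eps k)$, $\chi_\eps=\chi(\eps k)$ and $P^\eps_t=\tilde\chi(\eps k)e^{t\Lambda_\eps}$. The rescaling turns $W^\eps$ into a cylindrical Wiener process $W$ on $L^2(\T^2)$, and
\[
Z_\eps(t)=\int_0^tP^\eps_{t-s}\,\chi_\eps\sqrt{2\mu(\eps k)}\,|k|\,dW(s).
\]
Let $X=Z+w$ be the solution of \eqref{SCH} driven by this $W$. Its law does not depend on $\eps$. We show that $X_\eps-X\to0$ in probability. We may assume $\alpha\le1/4$ and $\kappa<\alpha$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. The Gaussian terms.}
The stationary variance associated with $Z_\eps$ is
\[
\sigma_\eps=\sum_{k\ne0}\frac{\chi(\eps k)^2\mu(\eps k)|k|^2}{-\Lambda_\eps(k)}=\frac\mu{2\pi\nu}\log\frac1\eps+c'+o(1),
\]
for some constant $c'$. Indeed, the summand is $\frac\mu\nu|k|^{-2}f(\eps k)$, where $f$ is smooth and compactly supported and $f(0)=1$. Define $c_*=\lim c_\eps+3gc'$. Then \eqref{tuning} gives
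\[
c_\eps-2Db_\eps=a_\eps-3g\sigma_\eps,\qquad a_\eps\to a .
\]

The Fourier modes of $Z_\eps$ are independent up to conjugation. They converge in $L^2(\Omega)$ to those of $Z$. Their variances are $\lesssim|k|^{-2}$, and their time increments have variance $\lesssim|k|^{-2}\min(1,|t-s||k|^4)$. Also, $\sigma_\eps-\mathbb EZ_\eps(t,x)^2$ is $O(1+|\log t|)$ and converges for $t>0$. So Wick's formula, dominated convergence and Gaussian hypercontractivity apply, as in the construction of the Wick powers \cite{DPD03}. They show that, in probability,
\begin{equation}\label{wick}
\begin{gathered}
Z_\eps\to Z\quad\text{in }C([0,T];\cC^{-\alpha}),\\
Z_\eps^2-\sigma_\eps\to Z^{:2:},\qquad Z_\eps^3-3\sigma_\eps Z_\eps\to Z^{:3:}\quad\text{in }L^{10}(0,T;\cC^{-1/4}).
\end{gathered}
\end{equation}

\textbf{Step 2. The scalar equation.}
Let $F_\eps(y)=g(y^3-3\sigma_\eps y)+a_\eps y$ and
\[
w_\eps(t)=P^\eps_t\chi_\eps X_0+\int_0^tP^\eps_{t-s}\Delta\chi_\eps F_\eps(\phi_\eps(s))\,ds .
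\]
By \eqref{flux} and Propositions \ref{prop-noise} and \ref{prop-reduction}, w.h.p.\ we have on $[0,\tau_\eps]$
\begin{equation}\label{decomposition}
\phi_\eps=Z_\eps+w_\eps+E_\eps,\qquad E_\eps(t)=P^\eps_t\big(\phi_\eps(0)-\chi_\eps X_0\big)+O_*(\eps^{c_0}).
\end{equation}
By \eqref{rosenthal}, w.h.p.\ the Littlewood--Paley block of $\phi_\eps(0)-\chi_\eps X_0$ at frequency $2^j$ is bounded by $\eps^{1-\kappa/4}2^j$ for every $j$. Only blocks with $2^j\lesssim\eps^{-1}$ occur. Hence
\begin{equation}\label{error}
\|E_\eps(t)\|_\infty\lesssim\eps^{-\kappa/4}\min(1,\eps t^{-1/4})+\eps^{c_0-C\kappa},\qquad
\sup_{t\le\tau_\eps}\|E_\eps(t)\|_{\cC^{-\alpha}}\to0 .
\end{equation}
Before $\tau_\eps$ we also have $\|\phi_\eps\|_\infty\lesssim\eps^{-\kappa}$. It follows that
\begin{equation}\label{replace}
F_\eps(\phi_\eps)-F_\eps(Z_\eps+w_\eps)\to0\qquad\text{in }L^{10}(0,\tau_\eps;L^\infty).
\end{equation}

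\textbf{Step 3. Stability.}
On each dyadic annulus, the multipliers $P^\eps_t\Delta\chi_\eps$ obey the same derivative bounds as $\Delta e^{-\nu t\Delta^2}$, and converge to it. As operators from $\cC^{-1/4}$ to $\cC^{1/2}$, they therefore have norm $\lesssim t^{-11/16}$, and their distance to the limit is $o(1)\,t^{-3/4}$.

Expand
\[
F_\eps(Z_\eps+w_\eps)=g\big(w_\eps^3+3Z_\eps w_\eps^2+3(Z_\eps^2-\sigma_\eps)w_\eps+Z_\eps^3-3\sigma_\eps Z_\eps\big)+a_\eps(Z_\eps+w_\eps),
\]
and compare with \eqref{shifted}. Multiplication is continuous from $\cC^{-1/4}\times\cC^{1/2}$ to $\cC^{-1/4}$. Let $d_\eps(t)=\|w_\eps(t)-w(t)\|_{\cC^{1/2}}$. As long as $t\le\tau_\eps$ and $d_\eps\le1$, \eqref{wick} and \eqref{replace} give
\[
d_\eps(t)\le\delta_\eps+\int_0^t(t-s)^{-3/4}\,\mathfrak h_\eps(s)\,d_\eps(s)\,ds .
\]
Here $\delta_\eps\to0$ in probability. The norms $\|\mathfrak h_\eps\|_{L^{10}(0,T)}$ are tight, by Proposition \ref{prop-global} and \eqref{wick}. Since $3/4<9/10$, H\"older's and Gronwall's inequalities show that $\sup_{t\le\tau_\eps}d_\eps(t)\to0$ in probability.

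\textbf{Step 4. Removal of the stopping time.}
By \eqref{decomposition}, \eqref{error}, Step 3 and Proposition \ref{prop-noise}, w.h.p.
\[
\sup_{t\le\tau}\|u(t)\|\lesssim\sup_{t\le\tau}\big(\|\phi(t)\|_\infty+\|(1-\sP)u(t)\|\big)\lesssim\eps^{-\kappa/4}.
\]
The path $t\mapsto\|u(t)\|$ is continuous, so $\tau_\eps=T$ w.h.p. Hence $\phi_\eps-X\to0$ in $C([0,T];\cC^{-\alpha})$ in probability.

The linear map $u\mapsto K*\bar u-\phi$ is regular, and its symbol vanishes at $k=0$. So the block of $X_\eps-\phi_\eps$ at frequency $2^j$ is $\lesssim\eps^{-\kappa}\min(1,\eps2^j)$. This gives $\|X_\eps-\phi_\eps\|_{\cC^{-\alpha}}\lesssim\eps^{\alpha-\kappa}\to0$, uniformly in time.

Finally, the unsmoothed field is the rescaling of $\bar u$. Against a fixed smooth test function it differs from $X_\eps$ by $O(\eps^{2-\kappa})$.
\end{proof}

\appendix
\section{Non-explosion of the stochastic Cahn--Hilliard equation}\label{sec-A}

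\begin{proof}[Proof of Proposition \ref{prop-global}]
For $s'\ge s$, $q\ge p$ and $t\le T$,
\begin{equation}\label{smoothing}
\|\Delta e^{-\nu t\Delta^2}\|_{B^s_p\to B^{s'}_q}\lesssim t^{-(2+s'-s+2/p-2/q)/4}.
\end{equation}
Write the bracket in \eqref{shifted} as $gw^3+F$, where $F=a_2w^2+a_1w+a_0$. The coefficients $a_j$ lie in $L^{10}(0,T;\cC^{-1/4})$. A contraction argument gives a unique local solution, which has mean zero. It can be continued as long as it stays bounded in $\cC^{1/2}$.

Let $\tau_*\le T$ be the maximal time of existence, and fix $t_0\in(0,\tau_*)$. On $[t_0,T]$ the $a_j$ are bounded in $\cC^{-\iota}$, where $\iota=10^{-3}/2$. Below, norms in time are taken over $[t_0,t]$ with $t<\tau_*$. Constants may depend on the realization, but not on $t$.

\textbf{Step 1. A critical bound.}
Let $\mathcal N=1+\|w\|_{L^6_tL^6}+\|w\|_{L^5_tB^{1/10}_5}$. Split $a_j=a_j'+a_j''$ at frequency $R\ge1$, so that
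\[
\|a_j'\|_\infty\lesssim R^{2\iota},\qquad\|a_j''\|_{\cC^{-1/20}}\lesssim R^{-1/40}.
\]
Split $F=F'+F''$ accordingly. Then $\|F''\|_{L^{5/2}_tB^{-1/20}_{5/2}}\lesssim R^{-1/40}\mathcal N^2$. Let
\[
w_1(t)=\int_{t_0}^t\Delta e^{-\nu(t-s)\Delta^2}F''(s)\,ds .
\]
By \eqref{smoothing} and Young's inequality in time, $\|w_1\|_{L^6_tB^{1/10}_6}\lesssim R^{-1/40}\mathcal N^2$. We choose $R=\mathcal N^{160}$, so that this norm is $\lesssim\mathcal N^{-2}$.

The difference $w_2=w-w_1$ solves
\[
\partial_tw_2=-\nu\Delta^2w_2+\Delta\big(gw_2^3+F'+g(w^3-w_2^3)\big).
\]
Here $\|w^3-w_2^3\|_{L^2_tL^2}\lesssim1$ and $|F'|\lesssim R^{2\iota}(1+w_1^2+w_2^2)$. Testing with $(-\Delta)^{-1}w_2$ gives $\|w_2\|_{L^4_tL^4}\lesssim R^{2\iota}$. Hence $\|F'\|_{L^2_tL^2}\lesssim R^{6\iota}$. Now test with $w_2$. The cubic term has a good sign, so
\[
\|w_2\|_{L^\infty_tL^2}+\|w_2\|_{L^2_tH^2}\lesssim R^{6\iota}.
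\]
These norms control $w_2$ in $L^6_tL^6$ and in $L^5_tB^{1/10}_5$. Thus $\mathcal N\lesssim\mathcal N^{960\iota}=\mathcal N^{0.48}$. So $\mathcal N$ stays bounded as $t\uparrow\tau_*$.

\textbf{Step 2. Regularity.}
Move $t_0$ so close to $\tau_*$ that $\tau_*-t_0$ and $\|w\|_{L^6_tL^6}$ are small. Let $\mathcal Z=L^{20}_tB^{1/10}_{20}$. With $1/p=1/3+1/20$, we have $\|w^3\|_{L^p_tB^{1/10}_p}\lesssim\|w\|_{L^6_tL^6}^2\|w\|_{\mathcal Z}$. The corresponding kernel in \eqref{smoothing} is $t^{-2/3}$. By the Hardy--Littlewood--Sobolev inequality, convolution with it maps $L^p_t$ to $L^{20}_t$.

Similarly, $a_2w^2$ is bounded in $L^{p'}_tB^{-1/20}_{p'}$ by $C\|w\|_{L^6_tL^6}\|w\|_{\mathcal Z}$, where $1/p'=1/6+1/20$. The exponent in \eqref{smoothing} is now below $5/6$, so Young's inequality applies. The term $a_1w$ gains a positive power of $\tau_*-t_0$, and $a_0$ contributes a constant. Altogether, $\|w\|_{\mathcal Z}\le C+\frac12\|w\|_{\mathcal Z}$.

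Hence $gw^3+F$ is bounded in $L^{20/3}_tB^{-1/20}_{20/3}$. The exponent in \eqref{smoothing} from this space to $\cC^{1/2}$ is $57/80<17/20$. So $w$ is bounded in $\cC^{1/2}$ up to $\tau_*$, and the solution exists on $[0,T]$.
\end{proof}

\begin{thebibliography}{BPRS93}

\bibitem[ARKL21]{ARKL21} T. Agranov, S. Ro, Y. Kafri and V. Lecomte. Exact fluctuating hydrodynamics of active lattice gases: typical fluctuations. \emph{J. Stat. Mech.} (2021), 083208.

\bibitem[BCD11]{BCD11} H. Bahouri, J.-Y. Chemin and R. Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem[BPRS93]{BPRS93} L. Bertini, E. Presutti, B. R\"udiger and E. Saada. Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE. \emph{Theory Probab. Appl.} 38 (1993).

\bibitem[BHP07]{BHP07} D. Bl\"omker, M. Hairer and G. A. Pavliotis. Multiscale analysis for stochastic partial differential equations with quadratic nonlinearities. \emph{Nonlinearity} 20 (2007).

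\bibitem[CNC18]{CNC18} F. Caballero, C. Nardini and M. E. Cates. From bulk to microphase separation in scalar active matter: a perturbative renormalization group analysis. \emph{J. Stat. Mech.} (2018), 123208.

\bibitem[CT13]{CT13} M. E. Cates and J. Tailleur. When are active Brownian particles and run-and-tumble particles equivalent? Consequences for motility-induced phase separation. \emph{EPL} 101 (2013), 20010.

\bibitem[CT15]{CT15} M. E. Cates and J. Tailleur. Motility-induced phase separation. \emph{Annu. Rev. Condens. Matter Phys.} 6 (2015).

\bibitem[DPD03]{DPD03} G. Da Prato and A. Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003).

\bibitem[Eri21]{Eri21} C. Erignoux. Hydrodynamic limit for an active exclusion process. \emph{M\'em. Soc. Math. Fr.} 169 (2021).

\bibitem[FR95]{FR95} J. Fritz and B. R\"udiger. Time dependent critical fluctuations of a one-dimensional local mean field model. \emph{Probab. Theory Related Fields} 103 (1995).

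\bibitem[GLP99]{GLP99} G. Giacomin, J. L. Lebowitz and E. Presutti. Deterministic and stochastic hydrodynamic equations arising from simple microscopic model systems. In \emph{Stochastic Partial Differential Equations: Six Perspectives}, Math. Surveys Monogr. 64, AMS, 1999.

\bibitem[GM22]{GM22} N. Gnan and C. Maggi. Critical behavior of quorum-sensing active particles. \emph{Soft Matter} 18 (2022).

\bibitem[GMW25]{GMW25} P. Grazieschi, K. Matetski and H. Weber. The dynamical Ising-Kac model in 3D converges to $\Phi^4_3$. \emph{Probab. Theory Related Fields} (2025). arXiv:2303.10242.

\bibitem[GJ13]{GJ13} M. Gubinelli and M. Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem[HH77]{HH77} P. C. Hohenberg and B. I. Halperin. Theory of dynamic critical phenomena. \emph{Rev. Mod. Phys.} 49 (1977).

\bibitem[IK50]{IK50} J. H. Irving and J. G. Kirkwood. The statistical mechanical theory of transport processes. IV. The equations of hydrodynamics. \emph{J. Chem. Phys.} 18 (1950).

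\bibitem[KEBT18]{KEBT18} M. Kourbane-Houssene, C. Erignoux, T. Bodineau and J. Tailleur. Exact hydrodynamic description of active lattice gases. \emph{Phys. Rev. Lett.} 120 (2018), 268003.

\bibitem[MPC21]{MPC21} C. Maggi, M. Paoluzzi, A. Crisanti, E. Zaccarelli and N. Gnan. Universality class of the motility-induced critical point in large scale off-lattice simulations of active particles. \emph{Soft Matter} 17 (2021).

\bibitem[MW17]{MW17} J.-C. Mourrat and H. Weber. Convergence of the two-dimensional dynamic Ising-Kac model to $\Phi^4_2$. \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem[PSV77]{PSV77} G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan. Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}, Duke Univ. Math. Ser. III, 1977.

\bibitem[PL19]{PL19} B. Partridge and C. F. Lee. Critical motility-induced phase separation belongs to the Ising universality class. \emph{Phys. Rev. Lett.} 123 (2019), 068002.

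\bibitem[RYZ21]{RYZ21} M. R\"ockner, H. Yang and R. Zhu. Conservative stochastic two-dimensional Cahn--Hilliard equation. \emph{Ann. Appl. Probab.} 31 (2021). arXiv:1802.04141.

\bibitem[SDS18]{SDS18} J. T. Siebert, F. Dittrich, F. Schmid, K. Binder, T. Speck and P. Virnau. Critical behavior of active Brownian particles. \emph{Phys. Rev. E} 98 (2018), 030601.

\bibitem[TC08]{TC08} J. Tailleur and M. E. Cates. Statistical mechanics of interacting run-and-tumble bacteria. \emph{Phys. Rev. Lett.} 100 (2008), 218103.

\bibitem[TNC18]{TNC18} E. Tjhung, C. Nardini and M. E. Cates. Cluster phases and bubbly phase separation in active fluids: reversal of the Ostwald process. \emph{Phys. Rev. X} 8 (2018), 031080.

\bibitem[WTS14]{WTS14} R. Wittkowski, A. Tiribocchi, J. Stenhammar, R. J. Allen, D. Marenduzzo and M. E. Cates. Scalar $\varphi^4$ field theory for active-particle phase separation. \emph{Nat. Commun.} 5 (2014), 4351.

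\bibitem[Wu25]{Wu25} Z. Wu. Fluctuating hydrodynamics of the Ising-Kac-Kawasaki model and nonlinear fluctuations near criticality. arXiv:2511.15263, 2025.

\bibitem[Yam26]{Yam26} K. Yamazaki. Remarks on the two-dimensional Cahn-Hilliard equation forced by divergence of space-time white noise. arXiv:2608.29534, 2026.

\bibitem[Zha26]{Zha26} Q. Zhang. Stochastic Cahn--Hilliard equation and $\phi^4_1$ Gibbs measure from one-dimensional Ising--Kac--Kawasaki dynamics. arXiv:2603.29923, 2026.

\end{thebibliography}

\end{document}
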